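\documentclass[a4paper]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}\newcommand{\T}{\mathbb{T}}\newcommand{\bH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}\newcommand{\OO}{\mathbb{O}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\cY}{\mathcal{Y}}\newcommand{\LI}{\mathcal{L}}
\newcommand{\p}{\mathfrak{p}}\newcommand{\n}{\mathfrak{n}}
\newcommand{\tG}{\widetilde{G}}\newcommand{\tX}{\widetilde{X}}
\newcommand{\tq}{\tilde{q}}\newcommand{\tn}{\tilde{n}}
\newcommand{\too}{\longrightarrow}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\St}{St}
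\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\cind}{c-ind}
\DeclareMathOperator{\HH}{H}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\FM}{FM}\DeclareMathOperator{\sph}{sph}
\DeclareMathOperator{\cont}{ct}\DeclareMathOperator{\diag}{diag}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem*{Hyp}{Hypothesis}
\newtheorem*{Main}{Theorem}

\title{Eisenstein classes, p-adic families and L-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gehrmann and Rosso computed automorphic $\LI$-invariants by derivatives of Hecke eigenvalues, provided that the group has discrete series and the eigenvariety is \'etale. We remove both hypotheses for $\PGL_n$ over a CM field $F$, using ordinary families on a large unitary group.

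Let $n\geq 3$ and let $\p$ be a prime of local degree at most $\frac12[F:\Q]$, for example any prime that is split over the totally real subfield. We show that the automorphic $\LI$-invariants at $\p$ agree, in every cohomological degree, with the Fontaine--Mazur $\LI$-invariants, under the necessary condition that the relevant local extension does not split. The same holds for $n=2$ if the inequality is strict. There is no assumption on $p$, on self-duality, on the residual representation or on the eigenvariety.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $C$ be an elliptic curve over $\Q$ with split multiplicative reduction at $p$ and Tate period $q_C$. Darmon used the cohomology of a $p$-arithmetic group to attach an $\LI$-invariant to the newform of $C$ (see \cite{Da}). It satisfies
\begin{align}\label{basic}
\LI(C)=\log_p(q_C)/\ord_p(q_C).
\end{align}
One proof expresses both sides through the derivative of the $U_p$-eigenvalue in the Hida family through $C$ (see \cite{GS} and \cite{BDI}).

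Gehrmann extended the construction to cuspidal representations $\pi$ of semi-simple groups that are cohomological for the trivial coefficient system and Steinberg at a prime $\p$ (see \cite{Ge}). If $\pi$ occurs in the degrees $q,\ldots,q+\delta$, he obtains a subspace
$$\LI_i^{(d)}(\pi,\p)\subseteq\Hom^{\cont}(F_\p^\ast,E)$$
for every simple root $i$ and every $0\leq d\leq\delta$. He conjectures that it is a hyperplane, that it does not depend on $d$, and that it is a Fontaine--Mazur $\LI$-invariant of the associated Galois representation. The main theorem of Gehrmann and Rosso (\cite{GR}, Theorem 3.16) computes this space from the family through $\pi$, if $\delta=0$ and the eigenvariety is \'etale over weight space.

For $\delta>0$ the family through $\pi$ does not cover weight space, and much less is known. Independence of $d$ follows from Venkatesh's conjecture on derived Hecke algebras (see \cite{Ge}). Section 5 of \cite{GR} contains partial results for Bianchi forms. Barrera Salazar, Graham and Williams proved the analogue of \eqref{basic} for $\GL_n$ over $\Q$, first for $n=3$ and $d=0$ in \cite{BGW1} and then for all $n$ and $d$ in \cite{BGW2}. The latter result assumes the non-abelian Leopoldt conjecture, a condition on the tangent space of the eigenvariety, that $p>2n$, that the residual representation is irreducible and decomposed generic, and that a local extension does not split.

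We treat $\PGL_n$ over a CM field $F$ with totally real subfield $F^+$, where $\delta=(n-1)[F^+:\Q]$. Of the assumptions just listed we keep only the last. The restriction $\rho_{\pi,\p}$ of the Galois representation of $\pi$ to a decomposition group at $\p$ is upper triangular, so it has $n-1$ consecutive two-dimensional subquotients.

\begin{Main}
Suppose that $[F_\p:\Q_p]\leq[F^+:\Q]$, with strict inequality if $n=2$. Let $\pi$ be a cuspidal automorphic representation of $\PGL_n(\A_F)$ that is cohomological for the trivial coefficient system and Steinberg at $\p$. If the $i$-th subquotient of $\rho_{\pi,\p}$ does not split, then
$$\LI_i^{(d)}(\pi,\p)=\LI_i^{\FM}(\rho_{\pi,\p})\quad\mbox{for all } 0\leq d\leq\delta.$$
\end{Main}

This is Theorem \ref{main}. The non-splitting condition is necessary for the equality, since otherwise the right hand side is the whole space. It is expected to hold always and is known for conjugate self-dual $\pi$. Nothing is assumed about $\pi$ at the other primes above $p$.

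In Section \ref{s1} we reduce to a Levi subgroup of semi-simple rank one. Its building is a tree, and so $\LI$-invariants can be read off from two cohomology classes at compact level.

In Section \ref{s2} we turn to a quasi-split unitary group. The cup product argument of Greenberg and Stevens, run over a big ordinary Hecke algebra, gives an exact relation between the $U_\p$-operator and the weight. With Emerton's ordinary parts \cite{Em} we convert this relation into maps from an extension of Steinberg representations to completed cohomology, in the spirit of Breuil \cite{Br}. This works modulo $p^r$ for middle degree classes that become interior at deeper level. The main external input is the quantitative vanishing theorem of A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW}, which refines that of Caraiani and Scholze \cite{CS}.

In Section \ref{s3} we move each class attached to $\pi$ into that middle degree. The use of boundary cohomology goes back to \cite{HLTT} and \cite{Sch}, and degree shifting to \cite{ACC} and \cite{CN}. Passing to deeper level to avoid nilpotent ideals was introduced in \cite{CGH}. A statement up to nilpotents would not suffice here, because the $\pi$-part of the cohomology has multiplicity $\binom{\delta}{d}$. We use the boundary stratum with Levi subgroup $\GL_n\times U(m,m)$ for large $m$, and for $n\geq 3$ we impose ordinarity on only $n-1$ of the $n$ coordinates at $\p$. This leaves enough room to shift by a cup product with a congruence class. Such a class dies in a finite cover, so no nilpotent ideal appears.

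Section \ref{s4} gives applications. The method does not reach the primes excluded by the inequality. For $n\geq3$ there is at most one of these above each $p$, and for $n=2$ the Bianchi case is among them. We do not treat totally real fields.

\subsection*{Notations}
Let $E/\Q_p$ be a sufficiently large finite extension with ring of integers $\cO$. We put $A=\cO/p^r$, where $r\geq1$ varies, and call an object \emph{uniform} if it does not depend on $r$. The $A$-dual of $V$ is $V^\ast$. Induction is smooth and unnormalized unless stated otherwise, and $\cind$ denotes induction with compact support. A subscript $0$ on a group of matrices denotes the subgroup of matrices that are integral together with their inverses. Cohomology at a compact level $C$ that is not open means the direct limit over the compact, open subgroups containing $C$.

We fix an isomorphism $\overline{\Q}_p\cong\C$. Uniformizers correspond to geometric Frobenius elements. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$.

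\subsection*{The setup}
Let $F$ be a CM field with complex conjugation $c$ and let $\p\mid p$ be a prime of $F$, with uniformizer $\varpi$ and valuation $\ord_\p$. Put $f=[F^+:\Q]$ and $e=[F_\p:\Q_p]$. Let $G=\PGL_{n,F}$ with $n\geq2$, so that $q=fn(n-1)/2$ and $\delta=f(n-1)$. We fix a cuspidal automorphic representation $\pi$ of $G$ such that
\begin{itemize}
\item $\pi$ is cohomological for the trivial coefficient system and
\item $\pi_\p$ is the Steinberg representation of $G_\p=G(F_\p)$.
\end{itemize}
Let $\rho_\pi$ be the semi-simple Galois representation attached to $\pi\otimes|\det|^{(1-n)/2}$ in \cite{HLTT} and \cite{Sch}.

\begin{Hyp}[D]
We have $e\leq f$, and $e<f$ if $n=2$.
\end{Hyp}

We put $n'=\max(n-1,2)$. Hypothesis (D) is used only through the inequality $n'e<nf$.

\section{Automorphic L-invariants}\label{s1}
We recall the two kinds of $\LI$-invariants and give a formula for the automorphic one in terms of classes modulo $p^r$.

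\subsection{Fontaine--Mazur $\LI$-invariants}
\begin{Lem}\label{slopes}
Let $\rho$ be a de Rham representation of $\Gal_{F_\p}$ whose Hodge--Tate weights at every embedding are $0,1,\ldots,\dim\rho-1$. Let $\chi_1,\ldots,\chi_b$ be smooth characters of $F_\p^\ast$ with values in $\overline{\Z}_p^\ast$. Suppose that the characters $\chi_l|\cdot|^{1-l}$ occur in the semi-simplified Weil--Deligne representation of $\rho$. Then each occurs exactly once, and $\rho$ has a stable flag $\mathrm{Fil}_1\subset\dots\subset\mathrm{Fil}_b$ with graded pieces $\chi_l\varepsilon^{1-l}$.
\end{Lem}
\begin{proof}
Normalize slopes so that $|\cdot|^{-1}$ has slope one. By weak admissibility the $l$ smallest slopes add up to at least $0+\dots+(l-1)$. Since $0,\ldots,b-1$ occur, induction shows that these are the $b$ smallest slopes and that all others are at least $b$. The part of slope less than $l\leq b$ is stable under Frobenius, monodromy and the descent data. Its Newton number is the smallest Hodge number that a subobject of rank $l$ can have. So it is weakly admissible, with Hodge--Tate weights $0,\ldots,l-1$ at every embedding.
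\end{proof}

By \cite{AHTW}, Theorem 1.2.1, the representation $\rho_\pi$ is de Rham at all primes above $p$, has Hodge--Tate weights $0,\ldots,n-1$, and satisfies local-global compatibility there up to semi-simplification. Hence $\rho_{\pi,\p}$ has a full flag with graded pieces $1,\varepsilon^{-1},\ldots,\varepsilon^{1-n}$. The subquotient $\mathrm{Fil}_{i+1}/\mathrm{Fil}_{i-1}$ defines, up to a scalar, a class
$$\kappa_i\in\HH^1(F_\p,E(1))=\widehat{F_\p^\ast}\otimes_{\Z_p}E,$$
where the hat denotes pro-$p$ completion. The Tate pairing of $\kappa_i$ with a homomorphism $\lambda\in\Hom^{\cont}(F_\p^\ast,E)$ is $\pm\lambda(\kappa_i)$, and one puts
$$\LI_i^{\FM}(\rho_{\pi,\p})=\{\lambda\mid\lambda(\kappa_i)=0\}.$$
The subquotient is crystalline if and only if $\ord_\p(\kappa_i)=0$.

\subsection{Cohomology of $\p$-arithmetic groups}
Let $B\subset G_\p$ be the \emph{lower} triangular Borel subgroup and $P_i\supset B$ the parabolic subgroup with a single $2\times2$ block, in the rows $i$ and $i+1$. (For the upper triangular Borel subgroup this root has the number $n-i$.) Let $I_\p$ be the upper triangular Iwahori subgroup. For a diagonal matrix $t$ put $\alpha(t)=t_i/t_{i+1}$. Given $\lambda\in\Hom^{\cont}(F_\p^\ast,E)$, let $\tau_\lambda$ be the representation of the torus with basis $\mathbf e_0,\mathbf e_1$ and
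$$t\mathbf e_0=\mathbf e_0+\lambda(\alpha(t))\mathbf e_1,\qquad t\mathbf e_1=\mathbf e_1.$$

Fix a neat level $K^\p$ at which $\pi$ has invariants. We write $X_C$ for the locally symmetric space of level $K^\p C$. For a $G_\p$-module $\mathcal V$ put
$$\bH^j(\mathcal V;R)=\HH^j\big(G(F),C(G(\A_F^{\p,\infty})/K^\p,\Hom(\mathcal V,R))\big).$$
If $C$ is compact and open, then $\bH^j(\cind_C^{G_\p}V;A)=\HH^j(X_C,V^\ast)$.

Take the locally analytic induction of $\tau_\lambda$, pull it back to $\Ind_{P_i}^{G_\p}E$ and push it forward to the Steinberg representation. The resulting extension descends to the generalized Steinberg quotient $v_{P_i}$ of $\Ind_{P_i}^{G_\p}E$. Cup product with it is a map
$$c_i^{(j)}(\lambda)\colon\bH^j(\St;E)[\pi]\too\bH^{j+1}(v_{P_i};E)[\pi],$$
and $\LI_i^{(d)}(\pi,\p)$ is the kernel of $\lambda\mapsto c_i^{(q+d)}(\lambda)$ (see \cite{GR}, Section 1). There are no sign characters, as $F$ has no real place. We use the following results of \cite{Ge} (Sections 2.2 and 3, in particular Proposition 3.6 and Corollary 3.8).

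\begin{Pro}[Gehrmann]\label{facts}
The following holds:
\begin{enumerate}
\item Evaluation at the characteristic function of $BI_\p$ is an isomorphism $\ev\colon\bH^j(\St;E)[\pi]\to\HH^j(X_{I_\p},E)[\pi]$. This space is non-zero for $q\leq j\leq q+\delta$.
\item The map $c_i^{(j)}(\ord_\p)$ is an isomorphism.
\item We have $\bH^j(\mathcal V;\cO)\otimes E=\bH^j(\mathcal V;E)$ for all integral generalized Steinberg representations $\mathcal V$, and hence for $\mathcal V=\Ind_{P_i}^{G_\p}\Z$.
\end{enumerate}
\end{Pro}

The outer automorphism of $G$ that preserves $B$ and $I_\p$ exchanges $(\pi,i)$ and $(\pi^\vee,n-i)$. Since $\rho_{\pi^\vee}=\rho_\pi^\vee\varepsilon^{1-n}$, it respects both kinds of $\LI$-invariants. We therefore \emph{assume from now on that $i<n'$}.

\subsection{Reduction to rank one}
Let $L\subseteq\GL_{n'}(F_\p)$ be the block diagonal group with one $2\times2$ block, in the rows $i$ and $i+1$, and all other blocks of size one. Placed in the upper left corner, it maps onto the Levi subgroup of $P_i$. We often identify its subgroups with their images. We use the following notation:
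\begin{itemize}
\item $Z\subset T$ are the centre and the diagonal torus of $L$, and $\alpha^\vee\colon F_\p^\ast\to T$ is the coroot of $\alpha$;
\item $B_L$ is the lower triangular and $N_L$ the upper unipotent subgroup of $L$;
\item $T^+=\{t\in T\mid\ord_\p t_1\geq\dots\geq\ord_\p t_{n'}\geq0\}$, and $z\in Z\cap T^+$ has positive valuations that decrease strictly from block to block;
\item $\overline N_G$ is the unipotent radical of $P_i$ and $N_G$ is its opposite;
\item $L^\circ\subset L$ is the subgroup on which all blocks have unit determinant.
\end{itemize}
The group $L^\circ$ acts on the Bruhat--Tits tree with an edge as fundamental domain. The stabilizer of this edge is the upper triangular Iwahori subgroup $I\subset L$. The stabilizers of its vertices are $J_0=L_0$ and a conjugate $J_1$ of $J_0$.

For a compact, open subgroup $J\subset L$ containing $Z_0$ and a smooth representation $V$ of $J/Z_0$ on a finite free $A$-module we define
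\begin{align}\label{jacquet}
\cH^j(X_J,V)=\varinjlim_{N_\ast}\HH^j(X_{JN_\ast},V).
\end{align}
Here $N_\ast$ runs through the increasing compact, open subgroups of $N_G$ normalized by $J$, and the transition maps are corestrictions. These groups admit restriction and corestriction in $J$ and conjugation by $L$. For any open subgroup $J\subseteq L^\circ$ containing $Z_0$ and any smooth $A[J/Z_0]$-module $V$ we put
$$\bH^j(J,V)=\bH^j\big(\cind_{J\overline N_G}^{G_\p}V;A\big).$$

\begin{Lem}\label{induction}
Let $J$ be compact and $V$ finite free. There is an isomorphism $\bH^j(J,V)\cong\cH^j(X_J,V^\ast)$, natural in $V$ and compatible with restriction in $J$. Let $C=\overline N_\ast JN_\ast$ be a compact, open subgroup to which $V$ extends with $\overline N_\ast$ and $N_\ast$ acting trivially. Then both groups are the summand of $\HH^j(X_C,V^\ast)$ on which $U_z$ is invertible.
\end{Lem}
\begin{proof}
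Write $C_h=z^hCz^{-h}=\overline N_hJN_h$. Send $v\in V$ to the function with support $\overline N_GC_h$ and value $gv$ at $g\in C_h$. This defines maps
$$\iota_h\colon\cind_{C_h}^{G_\p}V\too\cind_{J\overline N_G}^{G_\p}V.$$
They are compatible with the transition maps given by summation over $N_h/N_{h+1}$.

Let $g,g'$ lie in a fixed compact set and let $h\geq0$. If $\overline N_GC_hg$ meets $\overline N_GC_hg'$, then $g'g^{-1}\in N_hJ\overline N_GN_h$. The component in $\overline N_G$ is bounded independently of $h$, so it lies in $\overline N_h$ for large $h$, and then $C_hg=C_hg'$. The images of a given element under the transition maps are supported on cosets with representatives in a fixed compact set. Hence $\varinjlim\iota_h$ is injective. It is surjective because the sets $\overline N_GC_hg$ give arbitrarily fine partitions of any compact, open subset of $J\overline N_G\backslash G_\p$.

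On the finite groups $\HH^j(X_{C_h},V^\ast)\cong\HH^j(X_C,V^\ast)$ the transition maps induce $U_z$. So $\bH^j(J,V)$ is the inverse limit along $U_z$. Letting $h\to-\infty$ shows that \eqref{jacquet} is the direct limit along $U_z$. Both limits are the stated summand.
\end{proof}

Consequently, if $V$ is a countable increasing union of finite free $J$-modules $V'$, then $\bH^j(J,V)=\varprojlim\cH^j(X_J,V'^\ast)$.

Let $\St_L=(\Ind_{B_L}^LA)/A$ and let $\mathbf 1_D\in\St_L$ be the characteristic function of $D=B_LI$. Suppose that $\lambda$ has values in $\cO$, and view $\tau_\lambda$ as a smooth $A[T]$-module. Let $\cE_\lambda$ be the space of functions in $\Ind_{B_L}^L\tau_\lambda$ with constant $\mathbf e_0$-coordinate, modulo the constant multiples of $\mathbf e_1$. Writing $\deg$ for this coordinate, we have an exact sequence
$$0\too\St_L\too\cE_\lambda\xrightarrow{\deg}A\too0.$$

\begin{Lem}\label{tree}
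Let $\gamma_0\colon W\to W'$ be a $T_0$-equivariant map of smooth $T$-modules. Put $t=\alpha^\vee(\varpi)^{-1}$ and $\gamma_1=t\gamma_0t^{-1}$. For $\nu=0,1$ define a $J_\nu$-equivariant map
$$\gamma_{\nu\ast}\colon\Ind_{B_L}^LW\too\Ind_{B_L}^LW'$$
by $(\gamma_{\nu\ast}\varphi)(g)=\gamma_\nu(\varphi(g))$ for $g\in J_\nu$. Then $\gamma_{1\ast}\varphi-\gamma_{0\ast}\varphi$ is supported on $D$, and its value at $g\in I$ is $(\gamma_1-\gamma_0)(\varphi(g))$.
\end{Lem}
\begin{proof}
The maps are well-defined since $L=B_LJ_\nu$. The complement of $D$ is $B_LwI$, where $w\in J_0$ is the Weyl element, and $tw\in J_1$. For $g\in I$ both functions take the value $t\gamma_0(\varphi(wg))$ at $twg$.
\end{proof}

\subsection{A formula at compact level}
For $\psi\in\bH^j(J_\nu,\cE_\lambda)$ we write $\psi(\mathbf 1_D)\in\bH^j(I,A)$ for its restriction to $I$ evaluated at $\mathbf 1_D$. By Lemma \ref{induction} we may regard $\bH^j(I,A)$ as a subgroup of $\HH^j(X_{I_\p},A)$.

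\begin{Pro}\label{criterion}
Let $\xi\in\bH^j(\St;\cO)$ be $\pi$-isotypic after inverting $p$, and let $a_1,a_2\in\cO$. Suppose that for every $r$ there are classes $\psi_\nu\in\bH^j(J_\nu,\cE_\lambda)$, $\nu=0,1$, with
$$\psi_0(\mathbf 1_D)=a_1\ev(\xi)\quad\mbox{and}\quad\psi_1|_I-\psi_0|_I=\deg^\ast(a_2\ev(\xi)).$$
Then $2a_1\,c_i^{(j)}(\lambda)\xi=\pm a_2\,c_i^{(j)}(\ord_\p)\xi$, with a universal sign.
\end{Pro}
\begin{proof}
The chain complex of the tree gives, for every smooth $A[L^\circ/Z_0]$-module $V$, a Mayer--Vietoris sequence
$$\bH^j(L^\circ,V)\to\bH^j(J_0,V)\oplus\bH^j(J_1,V)\to\bH^j(I,V)\xrightarrow{\partial}\bH^{j+1}(L^\circ,V).$$
The Steinberg representation has no invariants under parahoric subgroups larger than $I_\p$. By \cite{Fr} and \cite{JS} the eigenvalues of $\pi$ therefore do not occur in the cohomology at such a level. By Lemma \ref{induction} there is a uniform spherical Hecke operator $\Delta_\pi$, non-zero on $\pi$, that kills $\bH^\bullet(J_\nu,A)$. So it kills the kernel of $\partial$ for $V=A$. It also kills the kernel of $\ev\colon\bH^j(L^\circ,\St_L)\to\bH^j(I,A)$, because the kernel of $\cind_I^{L^\circ}A\to\St_L$ is $\cind_{J_0}^{L^\circ}A\oplus\cind_{J_1}^{L^\circ}A$.

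By Proposition \ref{facts} there is a $\pi$-isotypic class $\xi'$ with $c_i^{(j)}(\lambda)\xi=c_i^{(j)}(\ord_\p)\xi'$. After uniform scaling, $\xi'$ is integral and this identity holds in $\bH^{j+1}(\Ind_{P_i}^{G_\p}\Z;\cO)$, where the cup products are formed with continuous $\cO$-valued functions. Reduce it modulo $p^r$ and pull it back along the natural maps $\cind_{L^\circ\overline N_G}^{G_\p}V\to\Ind_{P_i}^{G_\p}V$ for $V=\St_L,\cE_\lambda,A$. We obtain in $\bH^{j+1}(L^\circ,A)$ the equalities
\begin{align}\label{ordcup}
\cE_\lambda\cup\xi=\cE_{\ord_\p}\cup\xi'=\pm2\,\partial\ev(\xi').
\end{align}
For the second one apply Lemma \ref{tree} to $A\to\tau_{\ord_\p}$, $1\mapsto\mathbf e_0$. It shows that $\cE_{\ord_\p}$ splits over $J_0$ and over $J_1$, and that the two splittings differ by $-2\cdot\mathbf 1_D$.

The Mayer--Vietoris sequences come from short exact sequences of cochain complexes. Choose a cocycle $y$ representing $a_2\ev(\xi)$, and a cocycle $\psi$ representing $(\psi_0,\psi_1)$ whose image at level $I$ is exactly $\deg^\ast y$. Lift $y$ to a cochain $\tilde y$ at the levels $J_0,J_1$. Then $\psi-\deg^\ast\tilde y$ is a cochain for $(L^\circ,\cE_\lambda)$ with coboundary $-\deg^\ast d\tilde y$. Its restriction to $\St_L$ is therefore a class $\xi''\in\bH^j(L^\circ,\St_L)$ with
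$$\ev(\xi'')=a_1\ev(\xi)\quad\mbox{and}\quad\cE_\lambda\cup\xi''=\pm a_2\,\partial\ev(\xi).$$
The first equation gives $\Delta_\pi(\xi''-a_1\xi)=0$. With \eqref{ordcup} we conclude that $\Delta_\pi^2\ev(2a_1\xi'\mp a_2\xi)$ vanishes in $\HH^j(X_{I_\p},A)$ for all $r$. Hence $2a_1\xi'=\pm a_2\xi$ over $E$.
\end{proof}

\section{Ordinary families on unitary groups}\label{s2}
We prove a Galois theoretic Colmez--Greenberg--Stevens formula in the form of a relation in a big Hecke algebra. From it we construct classes like those of Proposition \ref{criterion} on a unitary Shimura variety.

\subsection{Cohomology}\label{ucoh}
Let $m\geq1$ and $\tn=2n+2m$. Let $\tG$ be the quasi-split unitary group in $\tn$ variables for $F/F^+$, defined by an antidiagonal form. Let $v$ be the place of $F^+$ below $\p$. Then $\tG_v\subseteq\GL_{\tn}(F_\p)$, with equality if $v$ splits. Let $Q=(L\times G')N_Q$ be the upper triangular parabolic subgroup of $\tG_p=\prod_{v'\mid p}\tG_{v'}$ for which $L$ is the upper left corner at $v$. Thus $G'$ is the product of the groups $\tG_{v'}$, $v'\neq v$, with $\GL_{\tn-n'}(F_\p)$ if $v$ splits and with a unitary group in $\tn-2n'$ variables otherwise.

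We fix a neat principal congruence subgroup as level away from $p$. Let $\tX_C$ be the locally symmetric space of level $C\subset\tG_p$. It has dimension $2\tq$ with $\tq=f(n+m)^2$. Let $\T^{\sph}$ be the $\cO$-algebra of spherical Hecke operators at the split places that are prime to $p$ and to the level. Fix a prime $\ell$, prime to $p$ and to the level, that splits completely in $F$. In terms of Satake parameters put
$$\Delta_\ell=\prod_{v'\mid\ell}\prod_{a\neq b}(X_{v',a}X_{v',b}^{-1}-\ell)\in\T^{\sph}.$$

\begin{Thm}[A'Campo--Hevesi--Thorne--Whitmore]\label{vanishing}
There are positive integers $b_1,b_2$, depending only on $\tn$, $F$ and $\ell$, such that $b_1\Delta_\ell^{b_2}$ kills $\HH^j(\tX_C,A)$ for all $j<\tq$ and all principal congruence subgroups $C$.
\end{Thm}
\begin{proof}
For the similitude group this is the theorem in \cite{AHTW}, Section 2.2. The space $\tX_C$ is a union of components of its Shimura variety (see \cite{CS}, Section 2.1).
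\end{proof}

Put $\widetilde\HH=\varinjlim_C\HH^{\tq}(\tX_C,A)$. The operator $\Delta_\ell$ is self-adjoint for Poincar\'e duality. By the Hochschild--Serre spectral sequence a uniform power $\Delta$ of $b_1\Delta_\ell^{b_2}$ therefore kills the following groups, for every compact $C$ and every finite free smooth $A[C]$-module $V$:
\begin{itemize}
\item[(V1)] $\HH^j(\tX_C,V)$ for $j<\tq$ and $\HH^j_c(\tX_C,V)$ for $j>\tq$;
\item[(V2)] the kernel and the cokernel of $\HH^{\tq}(\tX_C,V)\to(\widetilde\HH\otimes V)^C$.
\end{itemize}
For open $C$ it follows from (V1) that $\Delta$ also kills
\begin{itemize}
\item[(V3)] the torsion of $\HH^{\tq}(\tX_C,\cO)$ and the cokernel of $\HH^{\tq}_c(\tX_C,\cO)\to\HH^{\tq}_c(\tX_C,A)$.
\end{itemize}

For compact, open subgroups $J\subset L$ and $K'\subseteq G'_0$ we define $\cH^j(\tX_{JK'},V)$ as in \eqref{jacquet}, now with $N_\ast\subset N_Q$. Likewise
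$$\VV=\varinjlim_{N_\ast\subset N_Q}\widetilde\HH^{N_\ast},$$
formed with the trace maps, is a smooth representation of $L\times G'$.

A \emph{standard level} is a subgroup generated by $N_{L,0}N_{Q,0}$, by open subgroups $T'\subseteq T_0$ and $K''\subseteq G'_0$, and by a sufficiently deep principal congruence subgroup. It has \emph{trivial weight} if $T'=T_0$. The usual operators $U_t$, $t\in T^+$, act on cohomology of standard level. The \emph{ordinary part} is the summand on which they are all invertible. It is a module over $\T=\T^{\sph}[T]$, and hence over the completion $\widehat\T$ of $\T$ with respect to its ideals of finite index.

\subsection{Classical points}
Let $\Pi$ be a discrete automorphic representation of $\tG$ of our tame level that is cohomological for the trivial coefficient system. Suppose that $\Delta$ does not vanish on $\Pi$. A Speh factor in its parameter would give two Satake parameters with ratio $\ell$. So by Mok's classification (\cite{Mok}, completed by \cite{AGIKMS} and \cite{HD}) its base change is an isobaric sum of conjugate self-dual cuspidal representations. Let $\Pi_\p$ be the component at $\p$ of this base change. We need two known facts.
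\begin{itemize}
\item[(B1)] The representation $\Pi_\p$ is tempered. There is a Galois representation $\rho_\Pi$ attached to the base change twisted by $|\det|^{(1-\tn)/2}$. It is de Rham at $\p$ with Hodge--Tate weights $0,\ldots,\tn-1$ and satisfies local-global compatibility there (see \cite{Ca1} and \cite{Ca2}).
\item[(B2)] For $b\leq\tn/2$ call a character of $(F_\p^\ast)^b$ an \emph{exponent} if it occurs in the normalized Jacquet module for the standard parabolic subgroup with $b$ initial blocks of size one. Every exponent of $\Pi_v$ is an exponent of $\Pi_\p$.
\end{itemize}
If $v$ splits, (B2) is trivial since $\Pi_v=\Pi_\p$. Otherwise the sum of the characters in the packet of $\Pi_v$ transfers to the twisted character of $\Pi_\p$ (\cite{Mok}, Theorem 3.2.1), and (B2) holds because twisted transfer commutes with Jacquet functors (see \cite{Moe} and the appendices of \cite{Xu}).

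Let $\cY$ be the set of homomorphisms $y\colon\widehat\T\to\overline\Z_p$ with $y(\Delta)\neq0$ that occur in the ordinary part of the interior cohomology $\HH^{\tq}_!(\tX_C,\overline\Q_p)$ for some standard level $C$. We write $y|_T=(\chi_1,\ldots,\chi_{n'})$. Let $\Theta\in\Z[J_0]$ be the sum of a set of representatives of $J_0/I$.

\begin{Pro}\label{classical}
Let $y\in\cY$ occur at the standard level $C$.
\begin{enumerate}
\item The associated Galois representation $\rho_y$ has a $\Gal_{F_\p}$-stable flag of length $n'$ with graded pieces $\chi_l\varepsilon^{1-l}$.
\item The generalized eigenspace of $y$ is an eigenspace.
\item If $C$ has trivial weight and $\chi_i=\chi_{i+1}$, then $\Theta$ kills this eigenspace.
\end{enumerate}
\end{Pro}
\begin{proof}
Interior cohomology is a direct sum of finite parts of discrete automorphic representations, so we may work in a single $\Pi$. Vectors of finite slope inject into the Jacquet module. Thus $\mu=(\mu_1,\ldots,\mu_{n'})$ with $\mu_l=\chi_l|\cdot|^{(\tn+1)/2-l}$ is an exponent of $\Pi_v$. Now (B1), (B2) and Lemma \ref{slopes} give the first claim. They also show that each $\mu_l$ occurs exactly once in the cuspidal support of $\Pi_\p$.

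Embed $\Pi_v$ in the normalized induction of $\mu\otimes\Pi'$ with $\Pi'$ irreducible. No $\mu_l$ is an exponent of $\Pi'$, as otherwise $(\mu,\mu_l)$ would be an exponent of $\Pi_\p$. Moreover, the characters $\mu_l$ and their inverses have pairwise distinct slopes. By the geometric lemma the $\mu$-part of the Jacquet module of the induced representation is just $\mu\otimes\Pi'$. This proves the second claim.

In the situation of the third claim an eigenvector $w$ is fixed by $I$, since the operators $U_t$ lower the level. In the Jacquet module for $Q$ it generates a quotient of a principal series of $L$. The two constituents of this principal series are a character and a twist of the Steinberg representation. If $\Theta w\neq0$, then this quotient has a $J_0$-fixed vector, so the character occurs in it. Then $\mu$ with the entries $\mu_i$ and $\mu_{i+1}=\mu_i|\cdot|^{-1}$ interchanged is an exponent of $\Pi_\p$. But $\Pi_\p$ is generic, hence induced from unlinked segments. Since $\mu_i$ and $\mu_{i+1}$ occur only once, they lie in the same segment. So $\mu_i$ precedes $\mu_{i+1}$ in every exponent, a contradiction.
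\end{proof}

\subsection{The Galois theoretic Colmez--Greenberg--Stevens formula}\label{galois}
For the rest of this section we fix a homomorphism $\vartheta\colon\widehat\T\to\cO$ with the following properties:
\begin{itemize}
\item $\vartheta(\Delta)\neq0$ and $\vartheta$ is trivial on $T$;
\item there is a semi-simple Galois representation $\rho_\vartheta$ attached to $\vartheta|_{\T^{\sph}}$;
\item its restriction to $\Gal_{F_\p}$ has a stable flag with graded pieces $1,\ldots,\varepsilon^{1-n'}$, and each of these characters occurs only once as a constituent;
\item the class $\kappa\in\HH^1(F_\p,E(1))$ of $\mathrm{Fil}_{i+1}/\mathrm{Fil}_{i-1}$ is non-zero.
\end{itemize}
Let $\Sigma$ be a finite set of topological generators of $F_\p^\ast$ that consists of $\varpi$ and units.

\begin{Pro}\label{relation}
After rescaling $\kappa$ there are $s_u\in\widehat\T$, $u\in\Sigma$, such that
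$$\kappa=\sum_{u\in\Sigma}u\otimes\vartheta(s_u)\quad\mbox{and}\quad y\Big(\sum_{u\in\Sigma}s_u(\alpha^\vee(u)-1)\Big)=0\ \mbox{ for all } y\in\cY.$$
\end{Pro}
\begin{proof}
Let $\cR$ be the image of $\widehat\T$ in the product of copies of $\overline\Z_p$ indexed by $\cY\cup\{\vartheta\}$. It is a compact ring. By Chebotarev's theorem the traces of the $\rho_y$ form a continuous map $\tr\colon\Gal_F\to\cR$, which we extend $\cR$-linearly. The graded pieces of the flags form characters $\eta_l\colon\Gal_{F_\p}\to\cR^\ast$, and $\eta_i/\eta_{i+1}=\alpha^\vee\varepsilon$.

We first interpolate the extension classes. By the multiplicity assumption there is $g_0\in\cO[\Gal_{F_\p}]$ such that $\varepsilon^{1-i}(g_0)$ and $\varepsilon^{-i}(g_0)$ are simple eigenvalues of $\rho_\vartheta(g_0)$. Let $\Psi(X)$ be $\tn!$ times the characteristic polynomial of $g_0$. By Newton's identities it lies in $\cR[X]$. For $l=i,i+1$ write $\Psi(X)=(X-\eta_l(g_0))\Psi_l(X)$ and put
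$$\pr_l=\Psi'(\eta_l(g_0))\,\Psi_l(g_0)\in\cR[\Gal_{F_\p}].$$
At a point where $\eta_l(g_0)$ is a multiple root, $\pr_l$ acts as zero. At any other point it acts as a non-zero multiple of the projection onto the eigenline. That line lies in $\mathrm{Fil}_l$, and the projection kills $\mathrm{Fil}_{l-1}$. Hence, for any $g_1\in\Gal_F$, the function $b(g)=\tr(\pr_i\,g\,\pr_{i+1}\,g_1)$ on $\Gal_{F_\p}$ is at each point a multiple of the upper right matrix entry on $\mathrm{Fil}_{i+1}/\mathrm{Fil}_{i-1}$. So $\tilde b=b/\eta_{i+1}$ is a cocycle with values in $\cR(\alpha^\vee\varepsilon)$.

Since $\kappa\neq0$, some element $\pr_i\,g\,\pr_{i+1}$ acts non-trivially in $\rho_\vartheta$. The trace form on the semi-simple algebra spanned by $\rho_\vartheta(\Gal_F)$ is non-degenerate. We can therefore choose $g_1$ such that $\vartheta(\tilde b)$ represents a non-zero multiple of $\kappa$. Write its class in $\HH^1(F_\p,\cO(1))$ as $\sum_uu\otimes a_u$ with $a_u\in\cO$.

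Let $\mathfrak x\subset\cR$ be the kernel of $\vartheta$, and let $\mathfrak a\subseteq\mathfrak x$ be the ideal generated by the elements $\alpha^\vee(u)-1$, $u\in\Sigma$. Then $\alpha^\vee-1$ is a continuous homomorphism from $\Gal_{F_\p}$ to the finitely generated $\cO$-module $\mathfrak a/\mathfrak{xa}$. The cocycle relation reads
$$(\alpha^\vee(g)-1)\,\varepsilon(g)\,\tilde b(g')=\tilde b(gg')-\tilde b(g)-\varepsilon(g)\tilde b(g').$$
So the class $(\alpha^\vee-1)\cup\vartheta(\tilde b)\in\HH^2(F_\p,\mathfrak a/\mathfrak{xa}(1))$ dies in $\HH^2(F_\p,\cR/\mathfrak{xa}(1))$. By local duality $\HH^2(F_\p,W(1))=W$ for every pro-$p$ module $W$ with trivial action, so the class is already zero. This means that
$$\sum_ua_u(\alpha^\vee(u)-1)=\sum_ux_u(\alpha^\vee(u)-1)\quad\mbox{with } x_u\in\mathfrak x.$$
Let $s_u\in\widehat\T$ be a lift of $a_u-x_u$.
\end{proof}

\subsection{The automorphic Colmez--Greenberg--Stevens formula}
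Let $\OO\subseteq\VV^{N_{L,0}}$ be the union of the images of the ordinary parts of $\HH^{\tq}_c(\tX_C,A)$ over all standard levels $C$. Let $\OO_0\subseteq\OO$ be the union over the levels of trivial weight. Both are unions of finite $\T$-modules and are stable under $G'_0$. Emerton's adjunction (\cite{Em}, Theorem 4.4.6) gives a unique $L$-equivariant map
$$\Phi\colon\Ind_{B_L}^L\OO\too\VV$$
that sends the function with support $D$ and value $w$ on $N_{L,0}$ to $w$. By uniqueness it commutes with $G'_0$.

We multiply all $s_u$ by $q_\p\Delta^3$, where $q_\p$ is the norm of $\p$, and rescale $\kappa$ accordingly.

\begin{Lem}\label{torsion}
The following holds:
\begin{enumerate}
\item The operator $\sum_us_u(\alpha^\vee(u)-1)$ kills $\OO$.
\item Every $w\in s_\varpi\OO_0$ is fixed by $T\cap L^\circ$, and $\Phi$ kills the function with constant value $w$ on $L^\circ$.
\end{enumerate}
\end{Lem}
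\begin{proof}
Write $s'_u$ for the elements before multiplication. By Propositions \ref{classical} and \ref{relation} the operator $\Delta\sum_us'_u(\alpha^\vee(u)-1)$ kills ordinary interior cohomology with coefficients in $E$. If $y\in\cY$ occurs in trivial weight, the relation says that $y(s'_\varpi)=0$ or $\chi_i=\chi_{i+1}$. So in trivial weight $\Theta\Delta s'_\varpi$ kills this cohomology as well. By (V3) both statements hold for $\OO$, respectively $\OO_0$, after multiplying by $\Delta^2$.

This proves the first claim. It follows that every $w\in\Delta^3s'_\varpi\OO_0$ is fixed by $T_0$ and $\alpha^\vee(\varpi)$, and we have seen that $\Theta w=0$. The translates of $D$ under $J_0/I$ cover each point of $B_L\backslash L$ exactly $q_\p$ times. So $\Theta w$ is the image under $\Phi$ of the constant function with value $q_\p w$.
\end{proof}

Let $K'\subseteq G'_0$ be open and let $Y$ be a smooth representation of $K'$ on a finite free $A$-module.

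\begin{Def}
A class $x\in\HH^{\tq}(\tX_{IK'N_{Q,0}},Y)$ is potentially interior if, for some open normal subgroup $K''\subseteq K'$, its restriction to the level $IK''N_{Q,0}$ is the image of a $K'$-invariant class with compact support.
\end{Def}

For $\lambda\in\Hom^{\cont}(F_\p^\ast,\cO)$ we put $s_\lambda=2\,\alpha^\vee(\varpi)^{-1}\sum_u\lambda(u)s_u$. Then
\begin{align}\label{values}
\vartheta(s_\varpi)=\ord_\p(\kappa)\quad\mbox{and}\quad\vartheta(s_\lambda)=2\lambda(\kappa).
\end{align}

\begin{Thm}\label{CGS}
Let $x$ be ordinary and potentially interior. There are classes
$$\tilde\psi_\nu\in\varprojlim_V\cH^{\tq}(\tX_{J_\nu K'},V^\ast\otimes Y),\quad\nu=0,1,$$
where $V$ runs through the finite free $J_\nu$-submodules of $\cE_\lambda$, such that
$$\tilde\psi_0(\mathbf 1_D)=\Delta^3s_\varpi x\quad\mbox{and}\quad\tilde\psi_1|_I-\tilde\psi_0|_I=\deg^\ast(\Delta^3s_\lambda x).$$
\end{Thm}
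\begin{proof}
We first deform $x$ at deeper level. Choose a standard level $C$ of trivial weight that is normalized by $K'$. Take it so deep that it acts trivially on $Y$, that $\tau_\lambda|_{T_0}$ extends to it, and that $x$ lifts to a $K'$-invariant class $x_c\in\HH^{\tq}_c(\tX_C,Y)$. By (V1) the class $\Delta x_c$ lifts along $\tau_\lambda^\ast\to A$ to a class $x'_c\in\HH^{\tq}_c(\tX_C,\tau_\lambda^\ast\otimes Y)$. For $g\in K'$ the class $(g-1)x'_c$ maps to zero, so it comes from $\HH^{\tq}_c(\tX_C,Y)$. Restrict $x'_c$ to a standard level that acts trivially on $\tau_\lambda$, evaluate at $\mathbf e_0$ and project to the ordinary part. We obtain $x'\in\OO\otimes Y$ with
\begin{align}
(t-1)x'&=\lambda(\alpha(t))\Delta x&&\mbox{for } t\in T_0,\label{def1}\\
(g-1)x'&\in\OO_0\otimes Y&&\mbox{for } g\in K'.\label{def2}
\end{align}

Define $\gamma_0\colon\tau_\lambda\to\OO\otimes Y$ by $\gamma_0(\mathbf e_0)=s_\varpi x'$ and $\gamma_0(\mathbf e_1)=s_\varpi\Delta x$. It is $T_0$-equivariant by \eqref{def1}. With the notation of Lemma \ref{tree} put $\phi_\nu=\Phi\circ\gamma_{\nu\ast}$. By Lemma \ref{torsion} (2) it kills the constant function $\mathbf e_1$, so it defines a $J_\nu$-equivariant map
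$$\phi_\nu\colon\cE_\lambda\too\VV\otimes Y.$$
For $g\in K'$ the map $(g-1)\gamma_\nu$ kills $\mathbf e_1$, and by \eqref{def2} it sends $\mathbf e_0$ into $s_\varpi\OO_0\otimes Y$. It therefore turns elements of $\cE_\lambda$ into constant functions that are killed by $\Phi$. Hence $\phi_\nu$ takes values in $(\VV\otimes Y)^{K'}$.

Clearly $\phi_0(\mathbf 1_D)=\Delta s_\varpi x$. The difference $\gamma_1-\gamma_0$ kills $\mathbf e_1$. With $t=\alpha^\vee(\varpi)^{-1}$, Lemma \ref{torsion} (1) and \eqref{def1} give
\begin{align*}
(\gamma_1-\gamma_0)(\mathbf e_0)&=-t\,s_\varpi(\alpha^\vee(\varpi)-1)x'+2\lambda(\varpi)\,t\,s_\varpi\Delta x\\
&=t\sum_{u\neq\varpi}2\lambda(u)s_u\Delta x+2\lambda(\varpi)\,t\,s_\varpi\Delta x=\Delta s_\lambda x.
\end{align*}
By Lemma \ref{tree} we get $\phi_1-\phi_0=\deg(\cdot)\,\Delta s_\lambda x$.

It remains to descend. By (V2) the kernel and the cokernel of
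$$\cH^{\tq}(\tX_{JK'},V^\ast\otimes Y)\too\Hom_J(V,(\VV\otimes Y)^{K'})$$
are killed by $\Delta$. Send $\phi$ to $\Delta$ times any preimage of $\Delta\phi$. This is a well-defined map in the opposite direction, natural in $V$ and $J$, and both composites are $\Delta^2$. Apply it to $\phi_0$ and $\phi_1$.
\end{proof}

\section{Beyond discrete series: Eisenstein classes}\label{s3}
We fix a degree $j$ with $q\leq j\leq q+\delta$ and assume that $\kappa_i\neq0$. We construct a map from the middle degree cohomology of $\tX$ to the cohomology of $X$ in degree $j$. Then we show that the classes attached to $\pi$ are images of potentially interior classes.

\subsection{The Eisenstein point}
Choose $m$ with $2m\geq fn^2$. Let $P=MN$ be the upper triangular maximal parabolic subgroup of $\tG$ with $M=\mathrm{Res}_{F/F^+}\GL_n\times H$, where $H=U(m,m)$. Over $\Q$ we have $\dim N=f(4nm+n^2)$.

By limit multiplicities (see \cite{Cl} and \cite{Sh}) there is a cuspidal representation $\sigma$ of $H$ that is supercuspidal at some split place and is, at infinity, a discrete series with trivial infinitesimal character. Its base change is cuspidal. We take the tame level of $\tG$ so deep that $\pi\otimes\sigma$ has invariants under its intersection with $M$. Then we choose $\ell$.

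Let $\vartheta$ be trivial on $T$, and let it be given on $\T^{\sph}$ by the eigenvalues of $\Ind_P^{\tG}(\delta_P\cdot\pi\otimes\sigma)$, where $\delta_P$ is the modulus character. At a split place $w$ its Satake parameters are those of
$$\pi_w|\det|^{(\tn-n)/2},\qquad\sigma_w,\qquad\pi_{w^c}^\vee|\det|^{-(\tn-n)/2}.$$
For $w\mid\ell$ the parameters of $\pi_w$ and $\sigma_w$ have absolute value strictly between $\ell^{-1/2}$ and $\ell^{1/2}$ (see \cite{JS}). Since $(\tn-n)/2\geq2$, no ratio of two parameters equals $\ell$, and so $\vartheta(\Delta)\neq0$. The associated Galois representation is
$$\rho_\vartheta=\rho_\pi\oplus\rho_\sigma\varepsilon^{-n}\oplus\rho_\pi^{c,\vee}\varepsilon^{1-\tn}.$$
Its Hodge--Tate weights are distinct. Hence $\vartheta$ satisfies the assumptions of Section \ref{galois} with $\kappa=\kappa_i$.

\subsection{Congruence classes}
We write $P_p=M_pN_p$ for the points over $F^+\otimes\Q_p$. Put
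$$P'=P_p\cap G'=M'N'\quad\mbox{and}\quad N''=N_p\cap N_Q.$$
Then $N_p=N'\ltimes N''$ and $N_Q=N_G\ltimes N''$. Let $\n,\n',\n''$ be the Lie algebras of $N_p,N',N''$ over $\Q_p$. An element of $N''$ is determined by its entries in the first $n'$ rows and the last $\tn-n$ columns, so $\dim\n''\leq en'(n+2m)$. We put
$$k'=j+f-1+2fnm\quad\mbox{and}\quad k=\dim\n'-k'.$$
Since $j\leq\dim X=f(n^2-1)$, Hypothesis (D) gives
\begin{align}\label{room}
k\geq(fn-en')(n+2m)-j-f+1\geq n+2m-fn^2+1\geq2.
\end{align}

The group $M'$ is the product of $\GL_{n-n'}(F_\p)$, of the groups $\GL_n(F_w)$ for $w\mid p$, $w\neq\p$, and of $H_p$. Let $K_{M'}$ be the product of the maximal compact subgroup of the first factor with principal congruence subgroups of the others, so deep that $\pi\otimes\sigma$ has invariants under them. Put $K_{P'}=K_{M'}N'_0$. We take for $K^\p$ the image of the resulting level of $\GL_n$. This is harmless, since passing to a smaller $K^\p$ is injective on cohomology over $E$ and commutes with $c_i^{(j)}(\lambda)$.

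\begin{Lem}\label{classes}
There are a continuous representation $\mathbf Y$ of $K_{M'}$ on a finite free $\cO$-module and continuous cohomology classes with integral coefficients
$$\mathbf a\in\HH^k(K_{P'},\mathbf Y\otimes\det\n'),\quad\mathbf b\in\HH^{k'}(K_{P'},\mathbf Y^\vee),\quad\mathbf c\in\HH^{\dim\n''}(J_0K_{P'}N''_0,\det\n'')$$
such that the restriction of $\mathbf c\cup\mathbf a\cup\mathbf b$ to $\HH^{\dim\n}(N_{p,0},\det\n)\cong\cO$ is non-zero.
\end{Lem}
\begin{proof}
We may invert $p$ and clear denominators at the end. The groups are open in connected algebraic groups over $\Q_p$, so by \cite{La} we may work with Lie algebra cohomology.

Take $\mathbf Y=\HH^{k'}(\n')$. It is non-zero by Kostant's theorem, as $0\leq k'\leq\dim\n'$. Since $M'$ is reductive, $(\HH^\bullet(\n')\otimes W)^{M'}$ is the relative cohomology of $(\mathrm{Lie}\,P',\mathrm{Lie}\,M')$ for every algebraic representation $W$ of $M'$. So its elements extend to $\mathrm{Lie}\,P'$. Let $\mathbf b$ extend the identity of $\mathbf Y$, and let $\mathbf a$ extend the tensor given by Poincar\'e duality for $\n'$. On $\n'$ their product is $\pm\dim\mathbf Y$ times the canonical top class.

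The projection onto $\n''$ along the subalgebra $\mathrm{Lie}(L\times P')$ defines an alternating form with values in $\det\n''$. It is a relative cochain of top degree, hence closed. Let $\mathbf c$ be its class. Its product with a top form on $\n'=\n/\n''$ is a top form on $\n$.
\end{proof}

These data are uniform. Now fix $r$ and put $Y=\mathbf Y/p^r$. Modulo $p^r$ the three classes and their coefficients are inflated from the quotients by principal congruence subgroups of some level $p^{r'}$. Choose $h$ so large that $N_h=z^hN_{G,0}z^{-h}$ is trivial modulo $p^{r'}$. Then $N^\sharp=N_hN''_0$ is an open subgroup of $N_{Q,0}$ normalized by $J_0K_{P'}$. Let $K''\subset G'$ be a principal congruence subgroup of level at least $p^{r'}$ that normalizes $N^\sharp$ and satisfies $K''\cap P'\subseteq K_{P'}$. We put
$$K'=K_{P'}K''.$$
Then $K'\cap P'=K_{P'}$, and $Y$, $\det\n'$, $\mathbf a$ and $\mathbf b$ are defined on $K'/K''$. Moreover, $\mathbf c$ defines a class of $IK_{P'}N^\sharp$, by reduction of matrices modulo $p^{r'}$.

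\subsection{Integration along the fibres}
Let $X_P$ be the open subset of the Borel--Serre boundary $\partial\tX_C$ attached to $P$ and to the trivial double coset (see \cite{NT}, Section 3.1). For $C=JK'N_\ast$ with $J\supseteq Z_0$ we have oriented fibre bundles
$$X_P\too X_{\GL_n}\times X_H\too X\times X_H.$$
The fibres of the first are compact nilmanifolds of dimension $\dim N$. Those of the second are copies of a compact abelian Lie group of dimension $f-1$, a quotient of the id\`ele class group. This group and $X_H$ do not depend on $r$, $J$ or $N_\ast$.

The determinant maps $X_{\GL_n}$ to a similar compact group and restricts to the $n$-th power map on the fibres. Pulling back a volume class gives $\theta\in\HH^{f-1}(X_{\GL_n},\cO)$, whose fibre integral is a uniform non-zero constant. Since $\sigma$ is cuspidal, we may choose classes $\omega,\omega'\in\HH^{fm^2}_c(X_H,\cO)$ with $\int\omega\cup\omega'\neq0$ such that $\omega'$ is a Hecke eigenclass with the eigenvalues of $\sigma^\vee$.

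For a finite free smooth $A[J/Z_0]$-module $V$ and $x\in\HH^{\tq}(\partial\tX_C,V\otimes Y)$ we define
$$\beta(x)=\int_{X_P/X}(x\cup\mathbf b)|_{X_P}\cup\omega'.$$
Its degree is $\tq+k'+fm^2-\dim N-(f-1)-2fm^2=j$.

\begin{Pro}\label{transfer}
This construction defines maps
$$\beta\colon\cH^{\tq}(\tX_{JK'},V\otimes Y)\too\cH^j(X_J,V).$$
They are natural in $V$ and commute with restriction and corestriction in $J$ and with conjugation by $L$. They are equivariant for $\T^{\sph}$, which acts on the target through a homomorphism to the spherical Hecke algebra of $G$. The composite of this homomorphism with the eigenvalues of $\pi$ is $\vartheta$.
\end{Pro}
\begin{proof}
The class $\mathbf b$ is inflated from $K'$, which commutes with $L$. So cup product with it commutes with all the operations. The groups $L$ and $N_Q$ lie in $P_p$. Hence, if we shrink $J$ or $N_\ast$, the preimage of $X_P$ is again $X_P$, and restriction to $X_P$ commutes with corestriction. Integration along fibres commutes with corestriction, since both are pushforwards, and with translation by $L$. It commutes with restriction in $J$, since the fibres do not change.

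At a place away from $p$ and the level, restriction to $X_P$ is equivariant for $P$. In the limit over all levels $P$ acts on the top cohomology of the nilmanifolds by $\delta_P$. So $\beta$ is equivariant for the Satake homomorphism that corresponds to $\pi'\mapsto\Ind_P^{\tG}(\delta_P\cdot\pi'\otimes\sigma)$.
\end{proof}

Let $\xi\in\bH^j(\St;E)[\pi]$ and put $x_0=\ev(\xi)$. The operators $U_t$ fix the Iwahori invariants of the Steinberg representation. After scaling we may therefore assume that $\xi$ is integral, that $\T$ acts on $x_0\in\HH^j(X_{I_\p},\cO)$ through $\vartheta$, and that $x_0$ lifts to a class with compact support.

\begin{Pro}\label{lift}
There is a uniform non-zero $a\in\cO$ such that for every $r$ there is an ordinary, potentially interior class $x\in\HH^{\tq}(\tX_{IK'N_{Q,0}},Y)$ with $\beta(x)=ax_0$.
\end{Pro}
\begin{proof}
We first work at the level $C=IK'N^\sharp$. Since $U_zx_0=x_0$, the translate $z^hx_0$ represents the element $x_0\in\cH^j(X_I,A)$ at the level $IN_h$. Let $x_1$ be a lift of it with compact support.

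The group $N_{p,0}$ is the pro-$p$ completion of the fundamental group of each nilmanifold, and the two groups have the same cohomology. So the top cohomology of the nilmanifolds is the local system $(\det\n)^{-1}$, and their orientation is a generating section $o$ of it. By Lemma \ref{classes} the integral of $o\cup\mathbf c\cup\mathbf a\cup\mathbf b$ over the nilmanifolds is a uniform non-zero constant. Put
$$\zeta=x_1\cup\omega\cup\theta\cup o\cup\mathbf c\in\HH^{\tq-k}_c(X_P,(\det\n')^{-1})$$
and extend it by zero to $\partial\tX_C$. By the projection formula $\beta(\zeta\cup\mathbf a)=a'x_0$ with a uniform $a'\neq0$. By (V1) there is a class $x\in\HH^{\tq}(\tX_C,Y)$ whose restriction to the boundary is $(\Delta\zeta)\cup\mathbf a$. It satisfies $\beta(x)=\vartheta(\Delta)a'x_0$.

Let $\tX''\to\tX_C$ be the covering with group $K'/K''$, and let $\mathcal F$ be a free group that surjects onto $K'/K''$. The cohomology of $\tX_C$ is the $K'/K''$-equivariant cohomology of $\tX''$. It maps multiplicatively to $\mathcal F$-equivariant cohomology, and the same holds for the boundary. By \eqref{room} the class $\mathbf a$ has degree at least two, so it vanishes on $\mathcal F$. Hence the image of $x$ in $\mathcal F$-equivariant cohomology vanishes on the boundary, and it lifts to the equivariant cohomology relative to the boundary. Forgetting the equivariance gives a $K'$-invariant class in $\HH^{\tq}_c(\tX'',Y)$ that lifts the restriction of $x$.

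Finally, corestrict both classes from $N^\sharp$ to $N_{Q,0}$ and project them to the ordinary part. By Proposition \ref{transfer} this does not change $\beta(x)$.
\end{proof}

\subsection{The main theorem}
\begin{Thm}\label{main}
Assume Hypothesis (D), and let $1\leq i\leq n-1$ be such that $\kappa_i\neq0$. Then $\ord_\p(\kappa_i)\neq0$, and for all $0\leq d\leq\delta$ and all $\lambda\in\Hom^{\cont}(F_\p^\ast,E)$ we have
$$c_i^{(q+d)}(\lambda)=\frac{\lambda(\kappa_i)}{\ord_\p(\kappa_i)}\cdot c_i^{(q+d)}(\ord_\p).$$
In particular, $\LI_i^{(d)}(\pi,\p)=\LI_i^{\FM}(\rho_{\pi,\p})$.
\end{Thm}
\begin{proof}
We may assume that $i<n'$ and that $\lambda$ has values in $\cO$. Let $j=q+d$ and let $\xi$ and $x_0$ be as above. For each $r$ apply Theorem \ref{CGS} to the class $x$ of Proposition \ref{lift}, and put $\psi_\nu=\beta(\tilde\psi_\nu)$. By Lemma \ref{induction} this is an element of $\bH^j(J_\nu,\cE_\lambda)$.

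By Proposition \ref{transfer} the map $\beta$ is $\T$-linear, hence $\widehat\T$-linear, on the finite ordinary parts at level $I$. Therefore $\beta(sx)=\vartheta(s)ax_0$ for all $s\in\widehat\T$. By \eqref{values} the classes $\psi_\nu$ satisfy the assumptions of Proposition \ref{criterion} with the uniform constants
$$a_1=a\,\vartheta(\Delta)^3\ord_\p(\kappa_i)\quad\mbox{and}\quad a_2=2a\,\vartheta(\Delta)^3\lambda(\kappa_i).$$
As $\xi$ was arbitrary, we conclude that
$$\ord_\p(\kappa_i)\,c_i^{(j)}(\lambda)=\pm\lambda(\kappa_i)\,c_i^{(j)}(\ord_\p).$$
By Proposition \ref{facts} the map $c_i^{(j)}(\ord_\p)$ is an isomorphism of non-zero spaces. Choosing $\lambda$ with $\lambda(\kappa_i)\neq0$ shows that $\ord_\p(\kappa_i)\neq0$. Choosing $\lambda=\ord_\p$ then shows that the sign is $+$.
\end{proof}

\begin{Rem}
Theorem \ref{main} can be read as a formula in terms of derivatives of Hecke eigenvalues, like Theorem 3.16 of \cite{GR}. Since $\vartheta(s_\varpi)\neq0$, the relation
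$$\alpha^\vee(\varpi)-1=\sum_{u\neq\varpi}\partial_u\cdot(\alpha^\vee(u)-1),\qquad\partial_u=-s_u/s_\varpi,$$
holds in the local ring of $\cR$ at $\vartheta$. The left hand side is the variation of the $U_\p$-eigenvalue and the $\alpha^\vee(u)$ are weight variables, so the $\partial_u$ play the role of partial derivatives. The space $\LI_i^{(d)}(\pi,\p)$ consists of all $\lambda$ with $\lambda(\varpi)=\sum_{u\neq\varpi}\vartheta(\partial_u)\lambda(u)$. In particular, it contains the derivative of $\alpha^\vee$ along every continuous tangent vector at $\vartheta$. The ring $\cR$ need not be \'etale over weight space.
\end{Rem}

\section{Applications}\label{s4}
We keep Hypothesis (D). The first consequence is Conjecture A of \cite{Ge} in our setting.

\begin{Cor}
If $\kappa_i\neq0$, then $\LI_i^{(d)}(\pi,\p)$ has codimension one, does not depend on $d$, and depends only on the local Galois representation $\rho_{\pi,\p}$.
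\end{Cor}

The next statement was obtained over $\Q$ in \cite{BGW2}, under the assumptions listed in the introduction.

\begin{Cor}
Each two-dimensional subquotient $\mathrm{Fil}_{i+1}/\mathrm{Fil}_{i-1}$ of $\rho_{\pi,\p}$ is either split or non-crystalline. If none of them splits, then $\rho_\pi$ satisfies local-global compatibility at $\p$, including the monodromy operator.
\end{Cor}
\begin{proof}
The first claim is the non-vanishing of $\ord_\p(\kappa_i)$ in Theorem \ref{main}. If it holds for all $i$, the monodromy operator has rank $n-1$.
\end{proof}

\begin{Cor}
The equality $\LI_i^{(d)}(\pi,\p)=\LI_i^{\FM}(\rho_{\pi,\p})$ holds for all $i$ and $d$ in each of the following cases:
\begin{enumerate}
\item $\pi$ is conjugate self-dual.
\item $\rho_\pi$ is the $(n-1)$-st symmetric power of the first \'etale cohomology of an elliptic curve $C/F$ with split multiplicative reduction at $\p$. In this case every $\LI_i^{(d)}(\pi,\p)$ is the space of homomorphisms that kill the Tate period $q_C$.
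\end{enumerate}
\end{Cor}
\begin{proof}
In the first case the monodromy operator has rank $n-1$ by \cite{Ca2}, so all $\kappa_i$ are non-zero. In the second case each $\kappa_i$ is a non-zero multiple of $q_C$.
\end{proof}

\end{document}
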